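\documentclass[a4paper,10pt,reqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{note}[lemma]{Note}
\numberwithin{lemma}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\lev}{lev}

\title{Quadratic growth of closed geodesics\\ on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent The theorem of Gromoll and Meyer produces infinitely many closed geodesics on a large class of simply connected manifolds, but gives no rate of growth. We prove a quadratic lower bound on compact simply connected homogeneous spaces. It requires neither invariance nor nondegeneracy of the metric, and holds for every Finsler metric outside a $C^0$-closed set of resonant metrics, for which the problem remains open. For instance, it holds on $SU(m)$ for every metric whose distortion from the bi-invariant one is less than $\sqrt{(m+1)/3}$. Two general results enter the proof. The homology of a Lie group raises the min-max levels of loop homology by a bounded amount, even when the group does not act isometrically, and a filtration of a polynomial ring that respects products and derivatives has only bounded gaps.
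\end{abstract}

\section{Introduction}

\subsection{Background and results}\label{Results}

Let $M$ be a closed simply connected manifold of dimension $n\geqslant 2$ with a Finsler metric $F$, which need not be reversible. Closed geodesics are nonconstant, and we identify two of them if they differ by a shift of the parameter. A closed geodesic $c$ has a length $\len(c)$, a Morse index $\ind(c)$, and a \emph{mean frequency}
\[\alpha(c)=\lim_{k\to\infty}\frac{\ind(c^k)}{\len(c^k)}.\]
Write $N(T)$ for the number of prime closed geodesics of length at most $T$. Write $P(T)$ for the number of distinct pairs $(\ind(c),\len(c))$, where $c$ runs over all closed geodesics of length at most $T$. Either number may be infinite. The second has the advantage that it is not inflated by continuous families. The basic existence result is the following.

\begin{theorem*}[Gromoll and Meyer \cite{GM}, Vigu\'e-Poirrier and Sullivan \cite{VS}, Matthias \cite{Ma}]
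If the ring $H^\ast(M;\Q)$ is not generated by one element, then $N(T)\to\infty$.
\end{theorem*}

The problem we consider is to attach a rate to this theorem. The obstacle is that a degenerate closed geodesic can carry an arbitrarily large amount of homology, so that Betti numbers cannot be converted into numbers of geodesics. We address the problem when $M$ is \emph{homogeneous}, meaning that some compact connected Lie group acts smoothly and transitively on it. The metric is not required to have any relation to the action.

Homology is taken with rational coefficients unless we say otherwise, and all classes are of pure degree. The \emph{level} $\lev(z)$ of a class $z\in H_\ast(\Omega M)$ is the infimum of those $\tau$ for which $z$ can be represented by based loops of length at most $\tau$. Letting $z$ range over the nonzero classes, we define the \emph{slopes}
\begin{equation}\label{Slopes}
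s_-=\liminf_{|z|\to\infty}\frac{\lev(z)}{|z|},\qquad s_+=\limsup_{|z|\to\infty}\frac{\lev(z)}{|z|}.
\end{equation}
They satisfy $0<s_-\leqslant s_+<\infty$, as was observed by Gromov \cite{Gr}. We call $F$ \emph{resonant} if $s_-=s_+$. The non-resonant metrics form a $C^0$-open set.

\begin{TheoremA}
Let $F$ be a non-resonant Finsler metric on a closed simply connected homogeneous manifold. Then there is $\kappa>0$ such that, for all sufficiently large $T$,
\begin{equation}\label{MainBounds}
P(T)\geqslant\kappa T^2,\qquad \sum_{\substack{c\ \mathrm{prime}\\ \len(c)\leqslant T}}\frac{1}{\len(c)}\geqslant\kappa T.
\end{equation}
In particular
\[\lim_{T\to\infty}\frac{N(T)}{T}=\infty,\qquad \limsup_{T\to\infty}\frac{N(T)}{T^2}>0.\]
All of this remains true, with a different $\kappa$, if we count only the geodesics whose mean frequency lies in a given nonempty open subinterval of $(1/s_+,1/s_-)$.
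\end{TheoremA}

The exponent in the bound for $P(T)$ is optimal for symmetric spaces of rank two; see Note~\ref{Sharp}. The hypothesis can be checked by comparison with a standard metric:

\begin{corollary*}
Let $F$ be any Finsler metric with $F_0\leqslant F\leqslant\lambda F_0$. The conclusions of Theorem A hold in each of the following cases.
\begin{enumerate}
\item $F_0$ is a product of arbitrary Riemannian metrics on $k\geqslant 2$ closed simply connected homogeneous manifolds of positive dimension, and $\lambda<\sqrt{k}$.
\item $F_0$ is a bi-invariant Riemannian metric on $SU(m)$, $m\geqslant 3$, and $\lambda<\sqrt{(m+1)/3}$.
\item $F_0$ is a symmetric Riemannian metric of rank at least two on a compact simply connected Lie group or on a complex or quaternionic Grassmannian, and $\lambda$ is less than the constant $\lambda_0>1$ of Proposition~\ref{Symmetric}.
\end{enumerate}
\end{corollary*}

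Theorem A falls short of a complete solution in two respects. It says nothing about resonant metrics. Also, the quadratic bound for \emph{prime} geodesics holds in the averaged form \eqref{MainBounds} and along a sequence of values of $T$; for every large $T$ we obtain only a superlinear bound.

\subsection{Relationship with previous estimates}

For simply connected manifolds, the general growth estimates assume nondegeneracy. The main one refines an estimate of Gromov \cite{Gr}. Here $LM$ is the free loop space.

\begin{theorem*}[Ballmann and Ziller \cite{BZ}]
For a bumpy Riemannian metric on a closed simply connected manifold there are $a,b>0$ such that $N(T)\geqslant a\max_{k\leqslant bT}\dim H_k(LM)$ for large $T$.
\end{theorem*}

For bumpy metrics on spaces of large rank this is stronger than Theorem A. The point of Theorem A is that it allows arbitrary degeneracy. Estimates that hold for all metrics are known on $S^2$, by work of Hingston \cite{Hi} and Albach \cite{Al}, and when $\pi_1$ is infinite abelian, by work of Bangert and Hingston \cite{BH}. For homogeneous spaces, McCleary and Ziller \cite{MZ} verified the hypothesis of Gromoll and Meyer outside rank one, which gives infinitely many closed geodesics but no rate. The main results of the recent preprints \cite{OA,CDZ,Fin} likewise concern existence. We know of no earlier superlinear bound that is valid throughout a neighbourhood of a symmetric metric on a simply connected manifold of dimension greater than two.

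\subsection{Relationship with resonance}

Our terminology comes from the following result, in which levels are defined for free loops just as they were for based loops.

\begin{theorem*}[Hingston and Rademacher \cite{HR}]
For any Finsler metric on $S^n$, $n>2$, there are $s,C>0$ such that $\bigl|\lev(z)-s|z|\bigr|\leqslant C$ for every nonzero $z\in H_\ast(LS^n)$.
\end{theorem*}

Cieliebak, Oancea and Shelukhin \cite{COS} have extended this to certain projective spaces, with suitable coefficients. In these situations the pairs (degree, level) stay near a single ray. We show that on a homogeneous space the ray is replaced by the sector between the slopes $s_-$ and $s_+$, and that the pairs (index, length) of closed geodesics fill this sector up to bounded error. Quadratic growth then comes from the area of the sector, and multiplicities are never needed.

Like \cite{GH,HR,COS}, we rely on the behaviour of levels under homology operations. Loop brackets were used to bound spectral invariants by Shelukhin \cite{Sh}, and a transitive action that is not isometric was used for the same purpose by Guillermou and Vichery \cite{GV} and by Viterbo \cite{Vi}.

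\subsection{Outline of the paper}

We first prove two general results, neither of which mentions closed geodesics.
\begin{enumerate}
\item \emph{Levels and Lie group actions.} If $G$ acts on $M$, then $H_\ast(G)$ acts on the homology of various spaces of loops. An element of $G$ can multiply lengths by a large factor. Nevertheless, we show in \S\ref{Actions} that the action on homology raises levels by at most an additive constant.
\item \emph{Level functions on polynomial rings.} In \S\ref{Polynomials} we show that if levels on a polynomial ring are subadditive under products and are not raised by derivatives, then their values have bounded gaps.
\end{enumerate}
Theorem A is then reduced to Theorem B, and this in turn to Theorem C.
\begin{enumerate}
\item \emph{Counting in a sector.} Theorem B, stated in \S\ref{SectionB}, gives a closed geodesic near each lattice point of a sector. Theorem A follows by counting.
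\item \emph{Passing to based loops.} Theorem C, stated in \S\ref{SectionC}, gives a closed geodesic near the degree and level of each class in $H_\ast(\Omega M)$. Together with \S\ref{Polynomials} it implies Theorem B.
\item \emph{Closing up.} In \S\ref{ProofC} we prove Theorem C by applying \S\ref{Actions} to a principal bundle over $LM$.
\end{enumerate}
The corollary is proved in \S\ref{Examples}.

\section{Levels and Lie group actions}\label{Actions}

In this section $M$ is any closed Finsler manifold. We give $LM$ the compact-open topology, and define the length of a continuous loop as the supremum of the lengths of inscribed geodesic polygons.

\begin{definition}
Given a space $X$ and a map $\pi\colon X\to M$, set
\[L_X=\{(\xi,\gamma)\in X\times LM\mid \gamma(0)=\pi(\xi)\},\]
and let $L_X^\tau$ be the subspace on which $\gamma$ has length at most $\tau$. The \emph{level} $\lev(y)$ of $y\in H_\ast(L_X)$ is the infimum of those $\tau\geqslant0$ for which $y$ lies in the image of $H_\ast(L_X^\tau)$. Taking $X=M$ gives $LM$, and taking $X$ to be a point gives $\Omega M$, with subspaces $\Omega^\tau$.
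\end{definition}

Suppose that a Lie group $G$ acts smoothly on $M$, that it also acts on $X$, and that $\pi$ is equivariant. Then $G$ acts on $L_X$ by $g(\xi,\gamma)=(g\xi,g\gamma)$, and $H_\ast(L_X)$ is a module over $H_\ast(G)$.

\begin{theorem}\label{ActionTheorem}
Let $G$ be compact, connected and simply connected. For each $\beta\in H_\ast(G)$ there is a constant $C_\beta$ such that
\[\lev(\beta y)\leqslant\lev(y)+C_\beta\qquad\text{for all }y\in H_\ast(L_X).\]
\end{theorem}

\begin{note}
When $M$ is oriented and $X=M$, this can be deduced from a formula of Hepworth \cite[Theorem 2.1]{He}. If $\beta$ is the homology suspension of a primitive class $a\in H_\ast(\Omega G)$, the formula reads $\beta y=\Delta(ay)-a\Delta(y)$, where $\Delta$ is the BV operator. The right hand side is controlled by the level estimates of \cite{GH,HR}. We need the case $X=G$, where loops cannot be rotated, so we construct a corresponding homotopy directly. Its middle stage is the sliding operation that underlies the loop bracket of Chas and Sullivan \cite{CS}.
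\end{note}

We record the elementary properties of levels in \S\ref{Levels} and prove the theorem in \S\ref{ActionProof}.

\subsection{Levels}\label{Levels}

\begin{lemma}\label{Straighten}
A map from a compact space to $L_X$ is homotopic, without changing its $X$-coordinate, to a family of broken geodesics that is continuous in the $H^1$ topology. If the original loops have length at most $\tau$, and $\varepsilon>0$, then the new loops can be chosen to have speed at most $\tau+\varepsilon$ everywhere.
\end{lemma}
\begin{proof}
Choose $k$ so large that every loop of the family sends every interval $[i/k,(i+1)/k]$ to a set of very small diameter. Replace each loop by the inscribed geodesic polygon with vertices at the times $i/k$. The new family is uniformly close to the old one and has the same basepoints, so the two are homotopic as required. The side lengths $l_1,\ldots,l_k$ depend continuously on the parameter and have sum at most $\tau$. Now reparametrise so that the $i$th side is traversed in time $(l_i+\varepsilon/k)/(\varepsilon+\sum_j l_j)$.
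\end{proof}

In particular, every class has finite level.

\begin{lemma}\label{Formal}
Let $z,z'\in H_\ast(\Omega M)$ and $\eta\in H^\ast(\Omega M)$.
\begin{enumerate}
\item $\lev(qz)=\lev(z)$ for $0\neq q\in\Q$, and $\lev(z+z')\leqslant\max(\lev(z),\lev(z'))$ when $|z|=|z'|$.
\item The Pontrjagin product satisfies $\lev(zz')\leqslant\lev(z)+\lev(z')$.
\item $\lev(\eta\cap z)\leqslant\lev(z)$.
\item There is a constant $C$ such that $|z|\leqslant C(\lev(z)+1)$ whenever $z\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first part is clear. The second holds because length is additive under concatenation, and the third by naturality of the cap product for $\Omega^\tau\hookrightarrow\Omega M$. For the last part, represent $z$ by loops of speed at most $\lev(z)+1$. Fix a sufficiently small $\rho>0$, depending only on $F$, and let $k=\lceil(\lev(z)+1)/\rho\rceil$. Inscribing polygons with vertices at the times $i/k$ shows that $z$ comes from the homology of an open subset of $M^{k-1}$. Hence $|z|\leqslant k\dim M$.
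\end{proof}

\subsection{Proof of Theorem~\ref{ActionTheorem}}\label{ActionProof}

\begin{proof}[Proof of Theorem~\ref{ActionTheorem}]
The classes $\beta$ for which the theorem holds are closed under products and linear combinations. By the Milnor--Moore theorem \cite[\S21]{FHT}, the algebra $H_\ast(G)$ is generated by Hurewicz images of maps $S^k\to G$, and here $k\geqslant2$. Compose such a map with a degree one map $S^{k-1}\times S^1\to S^k$ that collapses $S^{k-1}\times\{0\}$, where $S^1=\R/\Z$. We see that it suffices to treat $\beta=a_\ast[S^{k-1}\times S^1]$, where
\[a\colon S^{k-1}\times S^1\to G\]
is smooth and $a(u,0)=e$ for all $u$. By compactness there is $K$ such that all the loops $t\mapsto a(u,t)x$ with $x\in M$, and their reverses, have length at most $K$.

Given $u\in S^{k-1}$ and $\gamma\in LM$, define
\[R_{u,\gamma}\colon\R^2\to M,\qquad R_{u,\gamma}(t,v)=a(u,t)\gamma(v).\]
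This map is $1$-periodic in each variable, and it equals $\gamma(v)$ when $t\in\Z$. We next define a continuous family of polygonal paths $p_s\colon[0,1]\to\R^2$, $s\in[0,1]$, each parametrised proportionally to Euclidean arc length. The family passes through three stages:
\begin{align*}
&(t,0)\to(0,0)\to(0,1)\to(t,1),&&t\text{ increasing from $0$ to $1$},\\
&(1,0)\to(0,0)\to(0,v)\to(1,v)\to(1,1),&&v\text{ decreasing from $1$ to $0$},\\
&(1,0)\to(t,0)\to(1,0)\to(1,1),&&t\text{ increasing from $0$ to $1$}.
\end{align*}
Thus $p_0(r)=(0,r)$ and $p_1(r)=(1,r)$. The path $p_s$ runs from $(\theta(s),0)$ to $(\theta(s),1)$, where $\theta$ increases from $0$ to $1$ during the first stage and is constant afterwards. Since $p_1=p_0+(1,0)$, the formula
\[\Phi(u,s,(\xi,\gamma))=\bigl(a(u,\theta(s))\xi,\ R_{u,\gamma}\circ p_s\bigr)\]
defines a map $\Phi\colon S^{k-1}\times S^1\times L_X\to L_X$.

The vertical sides of $p_s$ lie on the lines $t=0$ and $t=1$, and together they traverse $\gamma$ exactly once in the forward direction. There are at most two horizontal sides, and each contributes length at most $K$. Therefore $\Phi$ sends $S^{k-1}\times S^1\times L_X^\tau$ into $L_X^{\tau+2K}$.

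The linear homotopy from $p_s$ to the path $r\mapsto(\theta(s),r)$ fixes the endpoints, and is constant for $s=0$ and $s=1$. It therefore induces a homotopy from $\Phi$ to the map
\[(u,s,(\xi,\gamma))\mapsto a(u,\theta(s))\cdot(\xi,\gamma).\]
As a map of the circle, $\theta$ has degree one, so that $\Phi_\ast([S^{k-1}\times S^1]\times y)=\beta y$. We may take $C_\beta=2K$.
\end{proof}

\section{Level functions on polynomial rings}\label{Polynomials}

Let $A=\Q[x_1,\ldots,x_r]$, $r\geqslant1$, be graded by assigning positive integer degrees to the $x_i$. Write $\partial_i=\partial/\partial x_i$.

\begin{definition}
A \emph{level function} assigns a real number $\psi(a)\geqslant0$ to each homogeneous $a\in A$, in such a way that $\psi(0)=0$ and
\begin{align*}
\psi(qa)&=\psi(a)\quad(0\neq q\in\Q),&\psi(a+b)&\leqslant\max(\psi(a),\psi(b))\quad(|a|=|b|),\\
\psi(ab)&\leqslant\psi(a)+\psi(b),&\psi(\partial_ia)&\leqslant\psi(a).
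\end{align*}
Its slopes $s_\pm(\psi)$ are defined as in \eqref{Slopes}. We set $D=\max_i|x_i|$ and $K=\max_i\psi(x_i)$.
\end{definition}

\begin{theorem}\label{GapTheorem}
Let $s_-(\psi)<s_1\leqslant s_2<s_+(\psi)$. For every sufficiently large integer $d$ and every $\tau\in[s_1d,s_2d]$, there is a nonzero homogeneous $a\in A$ with
\[d\leqslant|a|<d+2D,\qquad\tau<\psi(a)\leqslant\tau+K.\]
\end{theorem}

For $d\geqslant1$ let $V_d$ be the sum of the homogeneous parts of $A$ in degrees $d\leqslant e<d+2D$. It is nonzero, since it contains a power of $x_1$. In each degree the sets $\{\psi\leqslant\tau\}$ are nested subspaces of a finite dimensional space, so $\psi$ takes finitely many values there. Let $\lambda_-(d)$ and $\lambda_+(d)$ be the least and greatest values of $\psi$ on the nonzero homogeneous elements of $V_d$. The theorem follows at once from the next two lemmas. The first locates the extreme values, and the second fills in the interval between them.

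\begin{lemma}\label{Extremes}
We have $\limsup_{d\to\infty}\lambda_-(d)/d\leqslant s_-(\psi)$, and $\lambda_+(d)\geqslant s_+(\psi)\,d$ for every $d$. In particular $s_+(\psi)$ is finite.
\end{lemma}
\begin{proof}
Let $a\neq0$ be homogeneous of positive degree and let $k=\lfloor d/|a|\rfloor$. The least $j\geqslant0$ with $|a^kx_1^j|\geqslant d$ satisfies $j\leqslant|a|$, and $a^kx_1^j$ is a nonzero element of $V_d$. Hence
\[\lambda_-(d)\leqslant k\psi(a)+|a|K.\]
It follows that $\limsup\lambda_-(d)/d\leqslant\psi(a)/|a|$ for every such $a$, which gives the first claim.

A monomial of degree less than $d+D$ divides some monomial in $V_d$. Up to a nonzero scalar it is then an iterated derivative of that monomial, so its level is at most $\lambda_+(d)$. Any monomial of degree $e$ is a product of at most $e/d+1$ monomials of degree less than $d+D$: split off factors with degrees in $[d,d+D)$ for as long as possible. Consequently every element of degree $e$ has level at most $(e/d+1)\lambda_+(d)$. Dividing by $e$ and letting $e\to\infty$ gives the second claim.
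\end{proof}

\begin{lemma}\label{NoGap}
If $\lambda_-(d)\leqslant\tau<\lambda_+(d)$, then some homogeneous $a\in V_d$ satisfies $\tau<\psi(a)\leqslant\tau+K$.
\end{lemma}
\begin{proof}
Let $W\subset V_d$ be the graded subspace whose homogeneous elements are those of level at most $\tau$. By hypothesis it is neither $0$ nor $V_d$. Suppose that the conclusion fails, and let $a\in W$ be homogeneous. If $\partial_ia$ lies in $V_d$, then it lies in $W$. If $x_ia$ lies in $V_d$, then it too lies in $W$, because its level is at most $\tau+K$ and hence at most $\tau$.

When $|a|\geqslant d+D$, these two remarks show that $x_i\partial_ia\in W$. When $|a|<d+D$, they show that $\partial_i(x_ia)=a+x_i\partial_ia$ belongs to $W$. Thus $W$ is preserved by all the operators $x_i\partial_i$. Their simultaneous eigenspaces are the lines spanned by monomials, so $W$ is spanned by monomials.

Call two monomials in $V_d$ adjacent if one is $x_i$ times the other for some $i$. By the first paragraph, if one of two adjacent monomials lies in $W$ then so does the other. We claim that any two monomials in $V_d$ are joined by a chain of adjacent ones. Given a monomial that involves some $x_j$ with $j\neq1$, multiply it by $x_1$ if its degree is less than $d+D$, and divide it by $x_j$ otherwise. This process stays in $V_d$ and reaches a power of $x_1$ after finitely many steps. The powers of $x_1$ in $V_d$ are consecutive, and the claim follows. Therefore $W=V_d$, a contradiction.
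\end{proof}

\section{Statement of Theorem B and proof of Theorem A}\label{SectionB}

From now on $M$ is closed, simply connected and homogeneous, and $F$ is any Finsler metric on it.

\begin{TheoremB}
There is a positive integer $C$ with the following property. Let $s_-<s_1\leqslant s_2<s_+$. Then for every sufficiently large integer $d$ and every $\tau\in[s_1d,s_2d]$ there is a closed geodesic $c$ with
\[|\ind(c)-d|\leqslant C,\qquad|\len(c)-\tau|\leqslant C.\]
\end{TheoremB}

\begin{proof}[Proof of Theorem A]
Let $J$ be a nonempty open subinterval of $(1/s_+,1/s_-)$. It is enough to prove the theorem counting only geodesics with mean frequency in $J$, and we do so throughout. Choose $s_1<s_2$ with $[1/s_2,1/s_1]\subset J$. Consider the points $(d,\tau)$ of the lattice $(3C\Z)^2$ that satisfy
\[s_1d\leqslant\tau\leqslant s_2d,\qquad\tau\leqslant T-C.\]
Comparing with the area of this triangle, we find that their number is asymptotic to $(s_1^{-1}-s_2^{-1})T^2/(18C^2)$. Theorem B assigns a closed geodesic of length at most $T$ to all of them, apart from a number that is bounded independently of $T$. Different lattice points give different pairs $(\ind(c),\len(c))$.

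Every closed geodesic satisfies $|\ind(c)-\alpha(c)\len(c)|\leqslant n-1$; see \cite{Ra,HR}. The geodesic assigned to $(d,\tau)$ therefore has $\alpha(c)=d/\tau+O(1/\tau)$, which lies in $J$ once $\tau$ is large. This proves that $P(T)\geqslant\kappa T^2$ for some $\kappa>0$ and all large $T$.

A prime geodesic $c$ has at most $T/\len(c)$ iterates of length at most $T$, and they all have the same mean frequency. Writing $S(T)$ for the sum in \eqref{MainBounds}, we obtain $P(T)\leqslant T\,S(T)$, and so $S(T)\geqslant\kappa T$.

For the remaining assertions we may assume that $N(T)$ is always finite. For fixed $T_0\leqslant T$ we have $S(T)\leqslant S(T_0)+N(T)/T_0$, so that $\liminf N(T)/T\geqslant\kappa T_0$. Since $T_0$ is arbitrary, $N(T)/T\to\infty$. Finally, partial summation gives
\[S(T)=\frac{N(T)}{T}+\int_0^T\frac{N(t)}{t^2}\,dt.\]
If $N(t)\leqslant\varepsilon t^2$ for all large $t$, then the right hand side is at most $2\varepsilon T+O(1)$. Hence $\limsup N(T)/T^2\geqslant\kappa/2$.
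\end{proof}

\section{Statement of Theorem C and proof of Theorem B}\label{SectionC}

Write $M=G/H$, where $H$ is the stabiliser of the basepoint. We may assume that $G$ is compact, connected and simply connected. Indeed, the commutator subgroup of a transitive compact connected group is again transitive, because its orbit space is a simply connected homogeneous space of a torus, and we can pass to its universal cover. Then $H$ is connected.

\begin{TheoremC}
There is a constant $C_0$ such that, for every $z\in H_\ast(\Omega M)$ with $\lev(z)>1$, there is a closed geodesic $c$ with
\[|z|-n<\ind(c)\leqslant|z|+\dim G,\qquad\lev(z)-1\leqslant\len(c)\leqslant\lev(z)+C_0.\]
\end{TheoremC}

To deduce Theorem B we must relate $H_\ast(\Omega M)$ to the situation of \S\ref{Polynomials}. By the Milnor--Moore theorem, $H_\ast(\Omega M)$ is the universal enveloping algebra of the graded Lie algebra $\mathfrak{l}=\pi_\ast(\Omega M)\otimes\Q$, whose elements are primitive. The rational homotopy of $G$ and of $H$ is finite dimensional and lies in odd degrees. The exact sequence of $H\to G\to M$ therefore shows that $\mathfrak{l}$ is finite dimensional, and that its even part is the image of $\pi_\ast(\Omega G)\otimes\Q$. In particular the even part is abelian. It is nonzero, since otherwise $\pi_\ast(M)\otimes\Q$ would lie in even degrees and $H^\ast(M)$ would be a polynomial ring.

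Choose homogeneous bases $x_1,\ldots,x_r$ of the even part and $y_1,\ldots,y_m$ of the odd part of $\mathfrak{l}$, and set
\[A=\Q[x_1,\ldots,x_r]\subset H_\ast(\Omega M).\]
For $I\subset\{1,\ldots,m\}$ let $y_I$ be the product of the $y_i$, $i\in I$, in increasing order. By the Poincar\'e--Birkhoff--Witt theorem, the products of the $y_I$ with monomials in the $x_i$ form a basis of $H_\ast(\Omega M)$. Since the generators are primitive, this basis identifies $H_\ast(\Omega M)$ with $\Lambda(y_1,\ldots,y_m)\otimes A$ as a coalgebra.

\begin{lemma}\label{Restriction}
The restriction $\psi$ of $\lev$ to $A$ is a level function, and $s_\pm(\psi)=s_\pm$.
\end{lemma}
\begin{proof}
Let $\xi_i$ and $\eta_I$ be the cohomology classes dual to $x_i$ and $y_I$ with respect to our basis. The cap product with $\xi_i$ acts on $A$ as $\partial_i$. The axioms of a level function now follow from Lemma~\ref{Formal}.

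Clearly $s_-\leqslant s_-(\psi)$ and $s_+(\psi)\leqslant s_+$. Write a nonzero class as $z=\sum_I y_Ia_I$ with $a_I\in A$. The degrees of the nonzero $a_I$ differ from $|z|$ by a bounded amount. We have
\[\lev(z)\leqslant\max_I\bigl(\lev(y_I)+\psi(a_I)\bigr),\]
which gives $s_+\leqslant s_+(\psi)$. If $I$ is maximal under inclusion among the sets with $a_I\neq0$, then $\eta_I\cap z=\pm a_I$. Hence $\psi(a_I)\leqslant\lev(z)$, which gives $s_-(\psi)\leqslant s_-$.
\end{proof}

Together with Lemmas~\ref{Formal} and \ref{Extremes}, this also confirms that $0<s_-\leqslant s_+<\infty$.

\begin{proof}[Proof of Theorem B]
By Lemma~\ref{Restriction} and Theorem~\ref{GapTheorem}, for large $d$ and $\tau\in[s_1d,s_2d]$ there is a class $z$ with $d\leqslant|z|<d+2D$ and $\tau<\lev(z)\leqslant\tau+K$. For large $d$ its level exceeds $1$, so Theorem C applies. We may take $C$ to be any integer greater than both $2D+\dim G$ and $K+C_0+1$.
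\end{proof}

\section{Proof of Theorem C}\label{ProofC}

We apply \S\ref{Actions} with $X=G$ and with $\pi\colon G\to G/H$ the orbit map. The space $L_G$ has two descriptions. On the one hand it is a principal $H$-bundle over $LM$. On the other hand there is a homeomorphism
\begin{equation}\label{Splitting}
L_G\cong G\times\Omega M,\qquad(g,\gamma)\mapsto(g,g^{-1}\gamma),
\end{equation}
under which $G$ acts by left translation on the first factor. This homeomorphism does not preserve lengths, but the next lemma shows that it nearly preserves the levels that concern us.

\begin{lemma}\label{Comparison}
There is a constant $C_1$ such that, for every $z\in H_\ast(\Omega M)$, the class $[G]\times z\in H_\ast(L_G)$ satisfies
\[\lev(z)\leqslant\lev([G]\times z)\leqslant\lev(z)+C_1.\]
\end{lemma}
\begin{proof}
Over $e\in G$ the map \eqref{Splitting} does preserve lengths, so $[e]\times z$ has level at most $\lev(z)$. The class $[G]\times z$ is obtained from it by the action of $[G]\in H_\ast(G)$. The upper bound is therefore a case of Theorem~\ref{ActionTheorem}.

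For the lower bound, suppose that $[G]\times z$ comes from $Y=L_G^\tau$, and let $\varepsilon>0$. Choose an open ball $U\subset G$ around $e$ such that $g^{-1}$ increases lengths by a factor of at most $1+\varepsilon$ whenever $g\in U$. Write $Y_S$ for the part of $Y$ that lies over $S\subset G$. Then \eqref{Splitting} sends $Y_U$ into $U\times\Omega^{(1+\varepsilon)\tau}$. Using excision and the K\"unneth theorem we obtain a homomorphism
\begin{multline*}
H_\ast(Y)\to H_\ast(Y,Y_{G\setminus e})\cong H_\ast(Y_U,Y_{U\setminus e})\\
\to H_\ast\bigl((U,U\setminus e)\times\Omega^{(1+\varepsilon)\tau}\bigr)\cong H_{\ast-\dim G}(\Omega^{(1+\varepsilon)\tau}).
\end{multline*}
It is compatible, under the inclusions, with the corresponding homomorphism $H_\ast(G\times\Omega M)\to H_{\ast-\dim G}(\Omega M)$, which sends $[G]\times z$ to $\pm z$. Thus $\lev(z)\leqslant(1+\varepsilon)\tau$, as required.
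\end{proof}

Let $\Lambda$ be the space of $H^1$ loops in $M$, let $E(\gamma)=\int_0^1F(\dot\gamma)^2\,dt$, and let $\Lambda^\tau=\{E\leqslant\tau^2\}$. Loops in $\Lambda^\tau$ have length at most $\tau$. The following is a standard piece of Morse theory.

\begin{lemma}\label{Morse}
The lengths of closed geodesics form a set of measure zero. Suppose that $0<a<b$ lie outside this set and that $H_j(\Lambda^b,\Lambda^a)\neq0$. Then there is a closed geodesic $c$ with $a<\len(c)<b$ and $\ind(c)\leqslant j\leqslant\ind(c)+2n-1$.
\end{lemma}
\begin{proof}
We use the approximation of $\Lambda^b$ by a finite dimensional manifold of broken geodesics; see \cite[\S16]{Mi}, and \cite{Ra} for Finsler metrics. This does not change the homology of the pair. On the approximation $E$ is of class $C^1$, and it is smooth near its critical points of positive energy. These critical points are the parametrised closed geodesics, they have their usual indices, and their nullities are at most $2n-1$. The first assertion follows from Sard's theorem.

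The critical points with $a^2<E<b^2$ form a compact set. Make a $C^2$-small perturbation of $E$ near this set so that all critical points in this range become nondegenerate. By the Morse inequalities one of them has index $j$. If the perturbation is small enough, then continuity of the eigenvalues of the Hessian places $j$ between the index, and the index plus the nullity, of one of the original critical points.
\end{proof}

\begin{proof}[Proof of Theorem C]
By the first part of Lemma~\ref{Morse} we can choose numbers
\[\lev(z)-1<a<\lev(z),\qquad\lev(z)+C_1<b<\lev(z)+C_1+1\]
that are not lengths of closed geodesics. Note that $a>0$. Let $\hat\Lambda^\tau\to\Lambda^\tau$ be the pullback of the principal $H$-bundle $L_G\to LM$.

By Lemma~\ref{Comparison}, the level of $[G]\times z$ lies strictly between $a$ and $b$. By Lemma~\ref{Straighten}, this class is therefore the image of a class in $H_\ast(\hat\Lambda^b)$. It is not the image of a class in $H_\ast(\hat\Lambda^a)$, since $\hat\Lambda^a$ maps into $L_G^a$. Consequently
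\[H_{|z|+\dim G}(\hat\Lambda^b,\hat\Lambda^a)\neq0.\]
Since $H$ is connected, the Serre spectral sequence that converges to these groups has $E^2$ term $H_\ast(\Lambda^b,\Lambda^a)\otimes H_\ast(H)$. As $\dim G-\dim H=n$, we conclude that $H_j(\Lambda^b,\Lambda^a)\neq0$ for some $j$ with $|z|+n\leqslant j\leqslant|z|+\dim G$. Lemma~\ref{Morse} now supplies the required geodesic, with $C_0=C_1+1$.
\end{proof}

\section{Non-resonant metrics}\label{Examples}

It remains to prove the corollary of \S\ref{Results}. If $F_0\leqslant F\leqslant\lambda F_0$, then levels obey the same inequalities, so that
\[s_+(F)\geqslant s_+(F_0),\qquad s_-(F)\leqslant\lambda\,s_-(F_0).\]
Hence $F$ is non-resonant whenever
\begin{equation}\label{Criterion}
\lambda<s_+(F_0)/s_-(F_0).
\end{equation}
Since resonance is unaffected by scaling, this proves that non-resonance is a $C^0$-open condition. We now estimate the right hand side of \eqref{Criterion} in two situations.

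\begin{proposition}\label{Products}
Let $M_1,\ldots,M_k$ be closed simply connected homogeneous manifolds of positive dimension, with arbitrary Riemannian metrics. Then the product metric on $M=M_1\times\cdots\times M_k$ has $s_+/s_-\geqslant\sqrt{k}$.
\end{proposition}
\begin{proof}
Let $s=\max_is_-(M_i)$. The inclusion of $M_i$ in $M$ and the projection back to $M_i$ do not increase lengths. Classes from $\Omega M_i$ therefore keep their levels in $\Omega M$, and $s_+(M)\geqslant s$.

Let $\varepsilon>0$. By Lemmas~\ref{Extremes}, \ref{Restriction} and \ref{Straighten}, for all large $d$ there are nonzero classes $z_i\in H_\ast(\Omega M_i)$, of degree at least $d$, that are represented by loops of speed at most $(s+\varepsilon)d$. Their cross product is a nonzero class in $H_\ast(\Omega M)$ of degree at least $kd$, represented by loops of speed at most $\sqrt{k}(s+\varepsilon)d$. Hence $s_-(M)\leqslant s/\sqrt{k}$.
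\end{proof}

Now let $M$ be a compact simply connected symmetric space. Let $\mathfrak{a}$ be the tangent space of a maximal flat. Denote the positive restricted roots by $\varrho$ and their multiplicities by $m_\varrho$, normalised so that the conjugate points along $\exp(tX)$ occur when $t\varrho(X)\in\pi\Z\setminus\{0\}$. Set
\[\nu(X)=\frac1\pi\sum_{\varrho>0}m_\varrho|\varrho(X)|,\qquad X\in\mathfrak{a}.\]

\begin{proposition}\label{Symmetric}
Suppose that $H_\ast(\Omega M;\Z)$ has no $2$-torsion. Then the symmetric metric has $s_+/s_-=\lambda_0$, where
\[\lambda_0=\frac{\max_{|X|=1}\nu(X)}{\min_{|X|=1}\nu(X)}.\]
If $\dim\mathfrak{a}\geqslant2$ then $\lambda_0>1$.
\end{proposition}
\begin{proof}
We use the following results of Bott and Samelson \cite{BS}. The geodesics from the basepoint to a generic point of the flat are the curves $\exp(tX)$, where $X$ runs over a translate of a lattice in $\mathfrak{a}$. Such a geodesic has length $|X|$ and index $\nu(X)+O(1)$. The energy on the corresponding path space is a perfect Morse function over $\Z/2$.

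Under our hypothesis the rational and mod $2$ Betti numbers of the path space agree, so the energy is also perfect over $\Q$. The pairs (degree, level) of its nonzero homology classes are therefore exactly the pairs (index, length) of these geodesics. Replacing the path space by $\Omega M$ changes levels by a bounded amount. Thus $s_+$ and $s_-$ are the maximum and minimum of $|X|/\nu(X)$. The function $\nu$ is linear on a Weyl chamber, so it is not a multiple of $|X|$ when $\dim\mathfrak{a}\geqslant2$.
\end{proof}

\begin{proof}[Proof of the corollary]
In each case we apply \eqref{Criterion}. The first case follows from Proposition~\ref{Products}.

For the third case we check the hypothesis of Proposition~\ref{Symmetric}. For Lie groups it holds by a theorem of Bott \cite{Bo}. Consider the Grassmannian of $k$-planes in $\mathbb{C}^m$, with $2k\leqslant m$. The inclusion of the fibre $U(k)$ in the Stiefel manifold $V_k(\mathbb{C}^m)$ is null-homotopic, so the loop space of the Grassmannian is equivalent to $U(k)\times\Omega V_k(\mathbb{C}^m)$. The second factor is an iterated fibration of loop spaces of odd spheres, and so its homology is free. The homology of $U(k)$ is also free. The quaternionic case is the same, with $Sp(k)$ in place of $U(k)$.

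For the second case, $\mathfrak{a}$ is the hyperplane $\sum X_i=0$ in $\R^m$, and $\nu$ is a multiple of $\sum_{i<j}|X_i-X_j|$. On the chamber $X_1\geqslant\cdots\geqslant X_m$ this sum is the inner product with $(m-1,m-3,\ldots,1-m)$. Its maximum on the unit sphere is therefore $\sqrt{m(m^2-1)/3}$. Its minimum is attained on an edge of the chamber. On the $k$th edge it takes the value $\sqrt{mk(m-k)}$, which is least when $k=1$. Hence $\lambda_0=\sqrt{(m+1)/3}$.
\end{proof}

\begin{note}\label{Sharp}
Every closed geodesic of a compact symmetric space is carried by an isometry to one of the form $\exp(tX)$, $t\in[0,1]$, with $X$ in a fixed lattice in $\mathfrak{a}$. In rank two it follows that $P(T)=O(T^2)$. The symmetric metrics on $S^2\times S^2$ and $SU(3)$, for example, therefore show that the exponent in \eqref{MainBounds} cannot be increased for $P(T)$.
\end{note}

\end{document}
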